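\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Local growth and the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a continuous Markov evolution of height functions which, in both directions of time, is local and monotone and preserves Brownian motion with every drift. We show that it is the KPZ equation, possibly with zero nonlinearity, as soon as it smooths its initial data, or has a nondegenerate martingale part, or has the Edwards--Wilkinson limit at small scales. In this class, the KPZ equation is therefore the only crossover from Edwards--Wilkinson to the KPZ fixed point.

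No generator or driving noise is given in advance. The main tool is a Boltzmann--Gibbs principle that uses the maximum principle in place of a spectral gap.
\end{abstract}

\section{Introduction}

The equation of Kardar, Parisi and Zhang (1986),
$$
\partial_t h=\nu\,\partial_x^2h+\lambda(\partial_xh)^2+\sqrt{2\nu}\,\xi ,
$$
looks like the Edwards--Wilkinson equation ($\lambda=0$) at small scales, and like the KPZ fixed point at large scales. It is believed to be the only local process that connects the two. This is the renormalization form of the weak universality conjecture; for the picture, see Matetski, Quastel and Remenik (2021) and Section 2 of Hairer (2018). We prove uniqueness for monotone processes with Brownian stationary measures, as part of an intrinsic characterization of the equation.

Let $\cC$ be the set of continuous $f:\R\to\R$ for which the first of the quantities
$$
[f]=\sup_x\frac{|f(x)-f(0)|}{1+|x|},\qquad |f|_p=\sup_x\frac{|f(x)|}{(1+|x|)^p}
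$$
is finite. Let $B$ be standard two-sided Brownian motion.

A {\bf growth process} is a time-homogeneous Markov process $h_t\in\cC$, jointly continuous in time and space, that commutes with horizontal and vertical shifts and is monotone. Monotone means that for $f\le g$ and each $t$, the processes started from $f$ and $g$ can be coupled to be ordered at time $t$. The process is {\bf Brownian} if for every $v$, the law of $B+vx$ is stationary modulo constants. A growth process $\hat h$ is a {\bf reversal} of $h$ if, with both started from $B$, the pairs $(h_0,h_t)$ and $(\hat h_t,\hat h_0)$ have the same law modulo a common additive constant.

A {\bf functional} is a measurable function on $\cC$ that does not change when a constant is added to its argument. Fix $p>2$ and $q\ge2$. Functionals $R_\ell$, $0<\ell\le1$, form a {\bf local family} if $|R_\ell(0)|\le C$ and
\begin{equation}\label{e:loc}
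|R_\ell(f)-R_\ell(g)|\le C\,(1+\ell[f]^q+\ell[g]^q)\,|f-g|_p .
\end{equation}
Let $h^\ell_t(x)=\ell^{-1/2}h_{\ell^2t}(\ell x)$. We call $h$ {\bf local} if for some such $p,q$, the mean increments
$$
F_\ell(f)=E\big[h^\ell_1(0)\,\big|\,h^\ell_0=f\big]-f(0)
$$
form a local family, and, started from $B$, uniformly in $\ell\le1$,
\begin{equation}\label{e:noise}
E|h^\ell_1(0)|^5\le C,\qquad
E\big|\Cov\big(h^\ell_1(0),h^\ell_1(x)\,\big|\,h^\ell_0\big)\big|\le C(1+|x|)^{1-p}.
\end{equation}
In words, in a short time $\ell^2$ information travels a distance of order at most $\ell$. The terms with $q$ let it travel faster along steep profiles. These are only upper bounds; the constant process $h_t=h_0$ satisfies all of them.

Throughout, a {\bf KPZ equation} is a process $h_t(x+a_1t)+a_0t$, where $h$ is the Cole--Hopf solution with some $\nu>0$ and $\lambda\in\R$. We allow $\lambda=0$.

\begin{theorem}[Characterization theorem]\label{t:main}
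Let $h$ and its reversal be local Brownian growth processes. Then the following are equivalent.
\begin{enumerate}[(a)]
\item $h$ is a KPZ equation.
\item Smoothing: for each $0<t\le1$ and almost every Brownian path $f$, the influence measure $\mu_t(f,dy)$, defined on test functions $g$ by
$$
\tfrac{d}{d\delta}\big|_{\delta=0}\,E_{f+\delta g}\,h_t(0)=\int g(y)\,\mu_t(f,dy),
$$
is absolutely continuous.
\item Martingale part: for some test function $\psi$, started from $B$, the increment $J=\int\psi\,(h_t-h_0)$ satisfies, as $t\to0$,
$$
\Var E[J\,|\,h_0]=o(t),\qquad \liminf\, t^{-1}\Var J>0.
$$
\item Small-scale limit: started from $B$, as $\ell\to0$ the finite-dimensional laws of $(h^\ell_0,h^\ell_1)$ converge to those of an Edwards--Wilkinson equation.
\end{enumerate}
\end{theorem}

The influence measure always exists, see Section \ref{s:fun}. Conditions (b) and (c) mention no white noise, Laplacian or square; all three are conclusions. Condition (d) needs no rate. The range $p>2$ is sharp: the theorem is false for $p=2$, see Section \ref{s:ex}.

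The proof rests on the following result about Brownian motion alone. Write $f^{x,\ell}(z)=\ell^{-1/2}(f(x+\ell z)-f(x))$, and for a local family $R$ set
$$
S_\ell(R,\psi)=\int\psi(x)R_\ell(B^{x,\ell})\,dx,\qquad
\mathsf v(R_\ell)=\int\Cov\big(R_\ell(B),R_\ell(B^{z,1})\big)\,dz .
$$
Call $R$ {\bf centered} if $ER_\ell(B+vx)=0$ for all $v$ and $\ell$. A {\bf Lipschitz functional} is a bounded functional $W$ that is Lipschitz for the supremum norm. Its derivative $DW$ at $B$ is a random measure, and $DW[g]$ denotes the integral of $g$. We average over scales by
$$
\langle a_\ell\rangle_n=\frac1n\sum_{k=n+1}^{2n}a_{2^{-k}} .
$$

\begin{theorem}[Replacement theorem]\label{t:rep}
For every centered local family $R$ there are bounded numbers $\nu_\ell$ with the following property. For every test function $\psi$ and Lipschitz functional $W$,
$$
\Lambda_n(W)=\big\langle\,\ell^{-3/2}E[W\,S_\ell(R,\psi)]+\nu_\ell\,E\,DW[\psi]\,\big\rangle_n
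$$
satisfies $|\Lambda_n(W)|\le C_\psi\operatorname{Lip}(W)$. Moreover, $\Lambda_n(W)\to0$ if either
\begin{enumerate}[(i)]
\item $DW$ is a.s.\ absolutely continuous on $\R$, or
\item $\mathsf v(R_\ell)\to0$ as $\ell\to0$.
\end{enumerate}
\end{theorem}

Since $-E\,DW[\psi]=E[W\int\psi''B]$, this says that a centered local term can be replaced by a Laplacian. Monotonicity keeps densities Lipschitz, so such $W$ are all we need. The average over scales is there because Brownian motion has exceptional points at every scale, and $DW$ could concentrate on them.

\medskip
{\bf\noindent Consequences.}
Vir\'ag (2020) and Quastel and Sarkar (2023) show that for $\lambda\ne0$ and continuous initial data of linear growth, the 1:2:3 rescaled KPZ equation converges to the KPZ fixed point. This is up to a moving frame and a choice of units and sign. For $\lambda=0$ the process is Gaussian. With Theorem \ref{t:main} this gives

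\begin{corollary}[Unique crossover]
Among the processes of Theorem \ref{t:main}, those with an Edwards--Wilkinson limit at small scales and a KPZ fixed point limit at large scales are exactly the KPZ equations with $\lambda\neq0$.
\end{corollary}

In the reversible case, none of (b)--(d) has to be assumed.

\begin{corollary}\label{c:rev}
A local Brownian growth process that is its own reversal is constant in time or is an Edwards--Wilkinson equation.
\end{corollary}

In particular, this class contains no non-Gaussian reversible fixed point. This is a special case of the classification asked for in Open Problem 1 of Hairer (2018) and the remarks after it.

Our proof needs monotonicity, Brownian stationarity and the assumption on the reversal. We make no claim about crossovers without them. We also do not classify the processes for which (b)--(d) fail.

\medskip
{\bf\noindent Earlier work.}
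Weak universality is known for many given classes of models, see Bertini and Giacomin (1997), Gon\c calves and Jara (2014), Hairer and Quastel (2018), and Adhikari and Chatterjee (2022). The closest uniqueness result is that of Gubinelli and Perkowski (2018) for energy solutions. It also assumes Brownian marginals and a condition on the time reversal, but the Laplacian, the white noise and the quadratic drift are part of the definition. Tsai (2024), and Parekh (2024) in one dimension, characterize heat flows among linear flows with prescribed moments.

Deriving a deterministic PDE from monotonicity and locality goes back to Alvarez, Guichard, Lions and Morel (1993). For monotone growth rules, see Chatterjee and Souganidis (2021) and Chatterjee (2021).

We borrow three techniques. The dyadic sum in Theorem \ref{t:rep} is modeled on the second-order Boltzmann--Gibbs principle of Gon\c calves and Jara. The rotation in Lemma \ref{l:rot} is due to Maurey and Pisier, see Pisier (1986). The mollified Cole--Hopf transform, with its extra constant, follows Funaki and Quastel (2015) and Gubinelli and Perkowski. The Laplacian replacement has the same role as in the nongradient method of Varadhan (1993), but we construct no corrector.

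\medskip
{\bf\noindent Some notation.}
Test functions are smooth and compactly supported. We write $f(\psi)=\int f\psi$, $I\psi(y)=\int_{-\infty}^y\psi\,dB$ and $[f]_r=[f^{0,r}]$. The norm in $L^m$ is $\|\cdot\|_m$. A functional without an argument is evaluated at $B$. Constants never depend on $\ell$ or $n$.

\section{Functionals of Brownian motion}\label{s:fun}

\subsection*{Lipschitz functionals}

Let $W$ be a functional that is Lipschitz for the supremum norm. Choose functions $g_1,g_2,\dots$ whose derivatives are test functions and which, with the constants, span a dense subspace of $C[-\infty,\infty]$. Along the span of finitely many $g_i$, Wiener measure has absolutely continuous conditional laws. So Rademacher's theorem applies in each such span.

The Lipschitz bound extends the derivative to the closure. Thus a.s.\ there is a measure $DW$ on $[-\infty,\infty]$, of total variation at most $\operatorname{Lip}(W)$, so that
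$$
\tfrac{d}{d\delta}\big|_{\delta=0}W(B+\delta g)=DW[g]\qquad\text{for all }g\in C[-\infty,\infty].
$$
By monotonicity this applies to $E_fh_t(0)-f(0)$, and gives the influence measure. Gaussian integration by parts reads
\begin{equation}\label{e:ibp}
E\,DW[g]=E\Big[W\int g'\,dB\Big].
\end{equation}
It holds for compactly supported, square integrable $g'$ that are deterministic or adapted.

Let $L_rf$ be $f$ with its graph over $[-r,r]$ replaced by the chord. Let $b_r$ be an independent Brownian bridge on $[-r,r]$, extended by zero.

\begin{lemma}\label{l:rot}
Let $G$ be a functional in $L^2$, and let $\bar G(f)=EG(L_rf+b_r)$. Then for every Lipschitz functional $W$ we have $E[W(G-\bar G)]=E\,DW[V(\cdot\,;B)]$, where
$$
V(z;f)=\int_0^{\pi/2}E\big[G\big(L_rf+(f-L_rf)\cos u+b_r\sin u\big)\,b_r(z)\big]\,du .
$$
\end{lemma}

\begin{proof}
Write $B=L+b$ with $L=L_rB$. Then $b$ is a bridge, independent of $L$ modulo constants. The left side equals $E[G(L+b)(W(L+b)-W(L+b_r))]$. Set
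$$
x_u=b\cos u+b_r\sin u,\qquad y_u=b\sin u-b_r\cos u .
$$
Then $W(L+b)-W(L+b_r)=\int_0^{\pi/2}DW(L+x_u)[y_u]\,du$. To finish, note that $b=x_u\cos u+y_u\sin u$, and that $(x_u,y_u)$ has the law of $(b,b_r)$.
\end{proof}

\begin{lemma}\label{l:ac}
Let $A_n$ be random continuous functions supported in a fixed compact set, with $\sup|A_n|$ bounded in $L^2$. Assume that $\int kA_n\to0$ in $L^1$ for every bounded deterministic $k$. If $W$ is Lipschitz and $DW$ is a.s.\ absolutely continuous on $\R$, then $E\,DW[A_n]\to0$.
\end{lemma}

\begin{proof}
The density of $DW$ lies in $L^2(P;L^1(\R))$. Approximate it in this space by random functions that take finitely many bounded values.
\end{proof}

\subsection*{Most scales are typical}

Let
$$
N(f)=\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^{1/4}(1+|x|+|y|)^{3/4}} .
$$
Then $[f]\le N(f)$, and $N(B)$ has all moments. Modulo constants, the sets $\{N\le M\}$ are compact for $|\cdot|_p$. A horizontal shift by at most $1$ changes $[f]$ and $N(f)$ by at most a factor of $4$.

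\begin{lemma}\label{l:scales}
For every compact $K$, every $m<\infty$ and $n\ge1$,
$$
\Big\|\sup_{y\in K}\sum_{k=0}^nN(B^{y,2^{-k}})^2\Big\|_m\le Cn .
$$
\end{lemma}

\begin{proof}
Let $T(y)$ be the square root of the sum, so that $ET(y)\le C\sqrt n$. If $g'$ is supported in $\{a\le|x|\le2a\}$, then Cauchy--Schwarz gives $N(g)\le C\|g'\|_2\min(a,1/a)^{1/4}$. For a general Cameron--Martin function $g$, let $e_j$ be the $L^2$ norm of $g'$ on $\{2^{-j}\le|x-y|\le2^{1-j}\}$. Then
$$
N(g^{y,2^{-k}})\le C\sum_je_j2^{-|j-k|/4}.
$$
By Young's inequality, $T(y)$ is Lipschitz in the Cameron--Martin norm, uniformly in $n$. Gaussian concentration gives $P(T(y)>C\sqrt n+u)\le e^{-cu^2}$. Take a union bound over a $2^{-n}$-net of $K$, and use that $T(y)\le4T(y')$ when $|y-y'|\le2^{-n}$.
\end{proof}

\subsection*{Local families}

Let $\omega(u)=(1+u)(1+\ell u^q)$. A local family satisfies $|R_\ell(f)|\le C\omega([f])$. Let $R^s_\ell(f)$ be the value of $R_\ell$ at the continuous function that equals $f$ on $[-s,s]$ and is constant on each side. By \eqref{e:loc}, for $1/2\le s\le r$,
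\begin{equation}\label{e:trunc}
|R_\ell(f)-R_\ell^s(f)|\le C\,r^{1/2}s^{-p}\,(1+\ell[f]^q)\,[f]_r .
\end{equation}

\begin{lemma}\label{l:mix}
Let $R$ be a local family, and let $\psi$ be bounded with compact support.
\begin{enumerate}[(i)]
\item $|\Cov(R_\ell(B),R_\ell(B^{z,1}))|\le C(1+|z|)^{1/2-p}$.
\item $X_\ell=\ell^{-1/2}(S_\ell(R,\psi)-ES_\ell(R,\psi))$ is bounded in $L^4$. As $\ell\to0$, all limit points in law of $(X_\ell,B)$ are jointly Gaussian.
\item The family is precompact for pointwise convergence on $\cC$. On its closure, this convergence is metrizable, and is uniform on each set $\{N\le M\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:trunc} with $r=s$ we have $\|R_\ell-R^s_\ell\|_4\le Cs^{1/2-p}$. Translates of $R^s_\ell$ by more than $2s$ are independent, which gives (i).

Next, write $R_\ell$ as $R^1_\ell$ plus the sum of $R^{2s}_\ell-R^s_\ell$ over dyadic $s$. By the fourth moment bound for sums of independent variables, the term $s$ contributes at most $C\sqrt s\cdot s^{1/2-p}$ to $\|X_\ell\|_4$. This is summable. The central limit theorem for finitely dependent arrays applies to each $R^s_\ell$, jointly with the increments of $B$. This gives (ii).

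For (iii), on each set $\{[f]\le M\}$ the family is bounded and equicontinuous for the separable metric $|\cdot|_p$. Apply Arzel\`a--Ascoli.
\end{proof}

\section{The replacement theorem}

Fix $\alpha\in(0,1)$ so that $\gamma=p(1-\alpha)-2>0$. Fix an integer $\kappa$ with $\kappa\alpha/2\ge3/2+\gamma$. Given $r\ge1$, we will truncate at $s=r^{1-\alpha}/2$, so that
\begin{equation}\label{e:exp}
r^{1/2}s^{-p}+(s/r)^{\kappa/2}\le Cr^{-3/2-\gamma}.
\end{equation}

The first step is an equivalence of ensembles. A Brownian bridge behaves like Brownian motion with a random drift of negative variance. We reach this variance by extrapolating from positive ones.

\begin{lemma}\label{l:ens}
Let $R$ be a centered local family, and let $G_r(f)=ER_\ell(L_rf+b_r)$. For $r\ge1$,
$$
|G_r(f)|\le Cr^{-3/2-\gamma}\,\omega([f]_r).
$$
\end{lemma}

\begin{proof}
Write $\omega=\omega([f]_r)$. The slope $v$ of the chord satisfies $|v|\le2r^{-1/2}[f]_r$. Let $\zeta$ be an independent standard normal variable, and set
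$$
g_{-1}=L_rf+b_r,\qquad g_i=B+\big(v+\sqrt{i/(2r)}\,\zeta\big)x,\quad 0\le i<\kappa .
$$
For each $i$ and $m$, both $[g_i]$ and $[g_i]_r$ have $L^m$ norm at most $C(1+[f]_r)$. So by \eqref{e:trunc} and \eqref{e:exp}, replacing $R_\ell$ by $R^s_\ell$ changes $ER_\ell(g_i)$ by at most $Cr^{-3/2-\gamma}\omega$.

On $[-s,s]$, modulo constants, $g_i$ is a bridge plus an independent linear function. Its slope is normal with mean $v$ and variance $\tau_i=\frac1{2s}+\frac i{2r}$. This is also true for $i=-1$. Thus $ER^s_\ell(g_i)=u(\tau_i)$, where
$$
u(\tau)=ER^s_\ell\big(b_s+(v+\sqrt\tau\,\zeta)x\big).
$$
Differentiating the normal density gives $|u^{(\kappa)}(\tau)|\le C\tau^{-\kappa}\omega$ for bounded $\tau$. Since $\tau_{-1}\ge1/(4s)$, the $\kappa$th difference of $u(\tau_{-1}),\dots,u(\tau_{\kappa-1})$ is at most $C(s/r)^\kappa\omega$. By centering, $ER_\ell(g_i)=0$ for $i\ge0$. Solving for the term $i=-1$ gives the claim.
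\end{proof}

\subsection*{Proof of the replacement theorem}

Set $G_{1/2}=R_\ell$. For $r=1,2,4,\dots$, let $V_r$ be the function that Lemma \ref{l:rot} assigns to $G=G_{r/2}$ on $[-r,r]$. Here $\bar G=G_r$. By Lemma \ref{l:ens},
$$
|V_r(z;f)|\le Cr^{-1-\gamma}\,\omega([f]_r)\,\one_{|z|\le r},
$$
and $G_r\to0$ in $L^1$ as $r\to\infty$. Telescoping gives $E[WR_\ell]=\sum_rE\,DW[V_r]$. We apply this with $B^{x,\ell}$ in place of $B$ and integrate against $\psi$:
\begin{equation}\label{e:A}
\begin{gathered}
\ell^{-3/2}E[WS_\ell(R,\psi)]=\sum_rE\,DW[A_{\ell,r}],\\
A_{\ell,r}(y)=\int\psi(y-\ell z)\,V_r(z;B^{y-\ell z,\ell})\,dz .
\end{gathered}
\end{equation}
The chain rule supplies a factor $\ell^{1/2}$, and the change of variables a factor $\ell$. We define
$$
\nu_\ell=-\sum_r\int EV_r(z;B)\,dz .
$$
The terms of this sum are $O(r^{-\gamma})$. Both $\nu_\ell$ and $\Lambda_n$ are linear in $R$.

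The function $A_{\ell,r}$ vanishes at distance more than $r\ell$ from the support of $\psi$, and $|A_{\ell,r}(y)|\le Cr^{-\gamma}\omega([B^{y,r\ell}])$. We claim that for $r=2^j$,
\begin{equation}\label{e:sum}
\big\|\sup_y\,\langle|A_{\ell,r}(y)|\rangle_n\big\|_2\le C(1+j)\,2^{-j\gamma}.
\end{equation}
For each $\ell$ in the average, the supremum of $[B^{y,r\ell}]$ over the relevant $y$ has $L^m$ norm at most $C\sqrt n$. This is Lemma \ref{l:scales} when $r\ell\le1$. When $r\ell>1$, the supremum is at most $C[B^{0,r\ell}]$. Since $\ell\le2^{-n}$, the part of $\omega$ that carries the factor $\ell$ is bounded in $L^2$. For the rest of $\omega$, use $\sqrt n\le j$ when $j>n$. When $j\le n$, use Cauchy--Schwarz and Lemma \ref{l:scales} on the average itself. This proves \eqref{e:sum}.

The bound on $\Lambda_n$ follows. Also, for convergence we may treat each $r$ separately.

\medskip
{\bf\noindent Case (i).}
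For fixed $r$, the functionals $V_r(z;\cdot)$ form a local family, uniformly in $z$. For bounded $k$,
$$
\int kA_{\ell,r}=\int_{-r}^r\int k(x+\ell z)\psi(x)V_r(z;B^{x,\ell})\,dx\,dz .
$$
By Lemma \ref{l:mix}(ii), this is within $C\sqrt\ell$ of its mean in $L^4$. So Lemma \ref{l:ac} lets us replace $\langle A_{\ell,r}\rangle_n$ by its mean. Finally, $EA_{\ell,r}=\psi\int EV_r(z;B)\,dz+O(\ell)$ uniformly. Hence $\Lambda_n(W)\to0$.

\medskip
{\bf\noindent Case (ii).}
By Lemma \ref{l:mix}(iii), we can write $R_\ell=R^*_\ell+R^o_\ell$, where $R^o_\ell\to0$ pointwise and each $R^*_\ell$ is a limit point of the family as its index tends to $0$. By dominated convergence and Lemma \ref{l:mix}(i), every such limit point $R^*$ is centered and has $\mathsf v(R^*)=0$. It satisfies \eqref{e:loc} without the terms involving $q$.

First take the family $R^o$, and fix $r$. Then $\nu_\ell\to0$, and $\sup_z|V_r(z;f)|\to0$ for each $f$. By equicontinuity, this is uniform on $\{N\le M\}$. So with $N_y=N(B^{y,\ell})$, for every $M\ge1$ and uniformly in $y$,
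$$
|A_{\ell,r}(y)|\le o(1)+C\,N_y^2/M+C\ell\,(1+N_y)^{q+1}.
$$
Apply Lemma \ref{l:scales} and let $M\to\infty$. We get $\Lambda_n(W)\to0$ for $R^o$.

Next, we show that for a limit point $R^*$ and every $g$ with compactly supported $g'\in L^2$,
\begin{equation}\label{e:null}
\Delta_g(B):=\int\big(R^*((B+g)^{x,1})-R^*(B^{x,1})\big)\,dx=0\qquad\text{a.s.}
\end{equation}
The functional $\Delta_g$ is bounded by \eqref{e:loc}. The form $\mathsf v$ is nonnegative on the span of $R^*$ and the Cameron--Martin density $\Gamma$ of $g$. By Cauchy--Schwarz,
$$
E\Delta_g(B)=\int\Cov(\Gamma(B),R^*(B^{x,1}))\,dx=0 .
$$
So $E\Delta_g(B+g_1)=E\Delta_{g+g_1}(B)-E\Delta_{g_1}(B)=0$ for all such $g_1$. Cameron--Martin densities are total in $L^2$, and \eqref{e:null} follows.

Let $\Xi_\ell=\ell^{-3/2}S_\ell(R^*,\psi)$, and let $g'$ be supported in $[y-\ell,y+\ell]$. By \eqref{e:null} and scaling, we may replace $\psi(x)$ by $\psi(x)-\psi(y)$ when computing the effect of $g$. Hence a.s.
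\begin{align*}
|\Xi_\ell(B+g)-\Xi_\ell(B)|
&\le C\|g'\|_1\,\ell^{-2}\int\frac{|\psi(x)-\psi(y)|}{(1+|x-y|/\ell)^p}\,dx\\
&\le C\|g'\|_1(1+|y|)^{-2},
\end{align*}
using $p>2$. Cut a general compactly supported $g'$ into such pieces. The difference is then at most $C\|g'\|_2$. Since $E\Xi_\ell=0$, the Gaussian Poincar\'e inequality shows that $\Xi_\ell$ is bounded in $L^2$.

By \eqref{e:ibp}, for the family $R^*$ we have $\Lambda_n(W)=E[W\langle\Xi_\ell-\nu_\ell B(\psi'')\rangle_n]$. By case (i), this tends to $0$ when $W$ is a smooth bounded Lipschitz function of finitely many $B(\psi_i)$ with $\int\psi_i=0$. Such $W$ are dense in $L^2$, so it tends to $0$ for all $W$. \qed

\section{The generator of a local growth process}

Let $h$ and $\hat h$ be as in Theorem \ref{t:main}. Monotonicity enters through one inequality. If $\Gamma(f)$ is a function of $f(x_1),\dots,f(x_d)$ that is $1$-Lipschitz in each variable, then
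\begin{equation}\label{e:couple}
|E_f\Gamma(h_t)-E_g\Gamma(h_t)|\le\sum_i\,(2E_{f\vee g}-E_f-E_g)\,h_t(x_i).
\end{equation}
To see this, couple each process below the one started from $f\vee g$. The right side is at most $2d\sup|f-g|$. It is also controlled by \eqref{e:loc}, since $[f\vee g]\le[f]\vee[g]$.

\subsection*{The speed}

\begin{lemma}\label{l:speed}
There is a polynomial $j(v)=a_0+a_1v+\lambda v^2$ so that
\begin{equation}\label{e:j}
EF_\ell(B+\sqrt\ell\,vx)=\ell^{3/2}j(v)\qquad\text{for all }v\text{ and }\ell .
\end{equation}
\end{lemma}

\begin{proof}
Start $h$ from $B+vx$. For $t\le1$, the variable $h_t(0)$ is integrable by \eqref{e:noise} and \eqref{e:couple}. Its mean is bounded, and is additive in $t$ by stationarity. So the mean equals $tj(v)$ for some $j(v)$. This is \eqref{e:j}, and $j$ is continuous by \eqref{e:loc}.

Let $v$ range over a compact set, and take $r=1/\ell$ in \eqref{e:exp}. Replacing $F_\ell$ by $F^s_\ell$ changes \eqref{e:j} by $O(\ell^{3/2+\gamma})$. After this replacement, the left side has $\kappa$th derivative in $v$ of order $(s\ell)^{\kappa/2}=O(\ell^{3/2+\gamma})$, by the Cameron--Martin formula. So every $\kappa$th difference of $j$ is $O(\ell^\gamma)$, hence zero. Thus $j$ is a polynomial.

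Finally, $|F_\ell(f)|\le C\omega([f])$ gives
$$
\limsup_{\ell\to0}|\ell^{3/2}j(u/\sqrt\ell)|\le C(1+|u|)\qquad\text{for all }u .
$$
This rules out degree three or more.
\end{proof}

We now replace $h$ by $h_t(x-a_1t)-a_0t$, and $\hat h$ by $\hat h_t(x+a_1t)+a_0t$. At scale $\ell$, this is a horizontal shift by $O(\ell)$ and a vertical shift by $O(\ell^{3/2})$. It preserves all assumptions and each of (a)--(d). {\it From now on, $j(v)=\lambda v^2$.}

\subsection*{The drift}

Start $h$ from $B$, and write $t=\ell^2$ and $J_t=h_t-h_0$. By Lemma \ref{l:speed},
$$
R_\ell(f)=F_\ell(f)-\lambda\sqrt\ell\,\big((f(1)-f(0))^2-1\big)
$$
is a centered local family. With $u_x=(B(x+\ell)-B(x))/\ell$, we have
\begin{equation}\label{e:drift}
t^{-1}E[J_t(\psi)\,|\,B]=\ell^{-3/2}S_\ell(R,\psi)+\lambda\int\psi(x)\,(u_x^2-1/\ell)\,dx .
\end{equation}
Theorem \ref{t:rep} handles the first term. For the second, let $H_x(y)=\min(1,(y-x)_+/\ell)$. By \eqref{e:ibp}, $E[W(u_x^2-1/\ell)]=E[u_xDW[H_x]]$.

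Since $u_x$ is the derivative of a moving average of $B$, integration by parts in $x$ shows that $\int\psi(x)u_xH_x\,dx\to I\psi$ uniformly, in $L^1(P)$. So, uniformly over $W$ with bounded Lipschitz constant,
\begin{equation}\label{e:square}
E\Big[W\int\psi(x)(u_x^2-1/\ell)\,dx\Big]\to E\,DW[I\psi].
\end{equation}

\subsection*{The quadratic variation}

Let $J^\ell=h^\ell_1-h^\ell_0$ and $\sigma_\ell=\int\Cov(J^\ell(0),J^\ell(z))\,dz$. By \eqref{e:noise} and Lemma \ref{l:mix}(i), the integrand is at most $C(1+|z|)^{1-p}$ in absolute value. Hence
\begin{equation}\label{e:var}
\begin{gathered}
t^{-1}\Var J_t(\psi)=\sigma_\ell\int\psi^2+o(1),\\
t^{-1}\Var E[J_t(\psi)|B]=\mathsf v(F_\ell)\int\psi^2+o(1).
\end{gathered}
\end{equation}
Since $\mathsf v(F_\ell-R_\ell)=O(\ell)$, condition (c) says that $\mathsf v(R_\ell)\to0$ and $\liminf\sigma_\ell>0$.

\begin{lemma}\label{l:qv}
For every bounded functional $W$ and test functions $\psi,\tilde\psi$,
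$$
t^{-1}E[W\,J_t(\psi)J_t(\tilde\psi)]-\sigma_\ell\,EW\int\psi\tilde\psi\to0 .
$$
\end{lemma}

\begin{proof}
By polarization, take $\tilde\psi=\psi$. Let $c_\ell(z;f)$ be the covariance of $h^\ell_1(0)$ and $h^\ell_1(z)$ started from $f$. Then $t^{-1}E[J_t(\psi)^2|B]=X_\ell^2+Q_\ell$, where
$$
X_\ell=\ell^{-1/2}S_\ell(F,\psi),\qquad
Q_\ell=\iint\psi(x)\psi(x+\ell z)\,c_\ell(z;B^{x,\ell})\,dx\,dz .
$$
Since $EJ_t=0$, by \eqref{e:var} it suffices to show that both terms are asymptotically uncorrelated with $W$.

In $Q_\ell$, restrict to $|z|\le s$, and then cut off the two variables $h_1^\ell(\cdot)-f(0)$ at $\pm M$. By \eqref{e:noise}, the $L^1$ error is small uniformly in $\ell$ when $s$ and then $M$ are large. By \eqref{e:couple}, the new covariances form a local family, uniformly in $|z|\le s$. Lemma \ref{l:mix}(ii) now gives $Q_\ell-EQ_\ell\to0$ in $L^1$.

For $X_\ell$, let $g'$ be a test function. Then $|g^{x,\ell}(z)-\sqrt\ell\,g'(x)z|\le C\ell^{3/2}z^2$. By \eqref{e:loc} and \eqref{e:j}, $EF_\ell(B+g^{x,\ell})=O(\ell^{3/2})$, so $EX_\ell(B+g)\to0$. By the Cameron--Martin formula, $X_\ell\to0$ weakly in $L^2$. So in each Gaussian limit point of $(X_\ell,B)$, the two components are independent. Since $X_\ell^2$ is bounded in $L^2$, we get $\Cov(W,X_\ell^2)\to0$, first for continuous $W$ and then for all.
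\end{proof}

\subsection*{The generator}

Fix $\theta\in\R$. Let $\Phi(f)=\Psi(f(\psi_1),\dots,f(\psi_d))$, where $\Psi$ is smooth and bounded, with bounded derivatives. Assume that adding $c\int\psi_i$ to the $i$th argument, for all $i$, multiplies $\Psi$ by $e^{\mathrm i\theta c}$. Write $\Phi_i,\Phi_{ij}$ for the partial derivatives. Let
$$
\rho(f)=\exp\Big(\mathrm i\sum_k\theta_kf(x_k)\Big),\quad\sum_k\theta_k=-\theta,\qquad
\rho_s(f)=E_f\,\rho(\hat h_s).
$$
Then $\rho_s\Phi_i$ is a functional. By \eqref{e:couple} for $\hat h$, it is Lipschitz uniformly in $s\le1$.

\begin{proposition}\label{p:gen}
Assume that $\hat h$ satisfies (b), or that $h$ satisfies (c). There is $\nu\ge0$, positive in the second case, so that for all $\Phi,\rho$ as above and $T\le1$,
\begin{multline}\label{e:gen}
E\big[\rho(h_0)(\Phi(h_T)-\Phi(h_0))\big]\\
=\int_0^T\Big(\sum_iE\,D(\rho_s\Phi_i)[\lambda I\psi_i-\nu\psi_i]
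+\nu\sum_{i,j}E[\rho_s\Phi_{ij}]\int\psi_i\psi_j\Big)ds .
\end{multline}
\end{proposition}

\begin{proof}
Suppose that $\hat h$ satisfies (b). For $s>0$ and test functions $g\ge0$, the bound \eqref{e:couple} shows that $|D\rho_s[g]|$ is at most a constant times the integral of $g$ against finitely many translated influence measures of $\hat h$. So $D(\rho_s\Phi_i)$ is absolutely continuous on $\R$, and case (i) of Theorem \ref{t:rep} applies. If $h$ satisfies (c), case (ii) applies.

Choose a subsequence along which $\langle\nu_\ell\rangle_n\to\nu$ and $\langle\sigma_\ell\rangle_n\to\sigma\ge0$. Let $m(s)=E[\rho(h_0)\Phi(h_s)]$, a continuous function. By the Markov property and the definition of the reversal,
$$
m(s+t)-m(s)=E[\rho_s(h_0)(\Phi(h_t)-\Phi(h_0))].
$$
Expand $\Psi$ to second order in $\Delta=(J_t(\psi_i))_i$. For every $\delta>0$, the remainder is at most $C(\delta|\Delta|^2+\delta^{-2}|\Delta|^5)$. We have $E|\Delta|^2\le Ct$ by \eqref{e:var}, and $E|\Delta|^5\le Ct^{5/4}$ by \eqref{e:noise}. So the remainder contributes $o(t)$, uniformly in $s$.

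Divide by $t$, integrate over $s\in[0,T]$, and apply $\langle\cdot\rangle_n$. The left side converges to $m(T)-m(0)$. On the right, use \eqref{e:drift}, \eqref{e:square}, Theorem \ref{t:rep} and Lemma \ref{l:qv}, with dominated convergence in $s$. This gives \eqref{e:gen}, but with $\sigma/2$ in place of $\nu$ in front of the last sum.

To see that $\sigma=2\nu$, take $\rho=1$ and $\Phi=\cos Y$. Here $Y=B(\psi)=\int\eta\,dB$, where $\psi=-\eta'$ for a nonzero test function $\eta$. The identity becomes
$$
0=(\nu-\sigma/2)\,E\cos Y\int\psi^2-\lambda\,E\Big[\cos Y\int\psi\,I\psi\Big].
$$
The variable $\int\psi\,I\psi=\int\eta\psi\,dB$ is centered. It is independent of $Y$, because $\int\eta^2\eta'=0$. So $\sigma=2\nu$. Under (c), $\sigma>0$.
\end{proof}

\section{The characterization theorem}

We check in Section \ref{s:ex} that KPZ equations satisfy the assumptions of Theorem \ref{t:main}, as well as (b) and (d), and that their reversals are KPZ equations. Here we prove the other implications.

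\subsection*{Smoothing forces positive viscosity}

\begin{lemma}\label{l:pos}
If $\hat h$ satisfies (b), then $\nu>0$ in Proposition \ref{p:gen}.
\end{lemma}

\begin{proof}
Suppose $\nu=0$. We first show that $\lambda=0$, by testing \eqref{e:gen} at high frequency. Let $\eta$ be a test function on $[-1,1]$ with $\int\eta^2=1$. Set
$$
\eta_x(y)=\ell^{-1/2}\eta((y-x)/\ell),\qquad \psi_x=-\eta_x',\qquad Y_x=B(\psi_x).
$$
Take $\theta=0$ and $\Phi=\cos Y_x$. Use $\int\psi_xI\psi_x=-\frac12\int(\eta_x^2)'dB$, then \eqref{e:ibp} and $\int\psi_x\eta_x^2=0$. This turns \eqref{e:gen} into
\begin{equation}\label{e:high}
\begin{gathered}
E[(\rho_T-\rho)\cos Y_x]=\lambda\int_0^TE\,D\rho_s[g_x]\,ds,\\
g_x=-\sin Y_x\,I\psi_x+\tfrac12\cos Y_x\,\eta_x^2 .
\end{gathered}
\end{equation}
Let $c=E\cos Y_x=e^{-1/2}$. Gaussian integration by parts gives $Eg_x=c\,\eta_x^2$.

Integrate \eqref{e:high} against a test function $\varphi(x)$. The left side tends to $0$ with $\ell$, since $E\rho_T=E\rho$ and $Y$ has range of dependence $2\ell$. On the right, $g_x(y)=\partial_x\cos Y_x$ for $x\le y-\ell$, and $g_x(y)=0$ for $x\ge y+\ell$. So $\int\varphi(x)g_x(y)\,dx$ equals
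$$
\int_{y-\ell}^{y+\ell}\varphi(x)g_x(y)\,dx+\varphi(y-\ell)(\cos Y_{y-\ell}-c)
-\int_{-\infty}^{y-\ell}\varphi'(x)(\cos Y_x-c)\,dx .
$$
The supremum over $y$ of the last term tends to $0$ in $L^1$. The first two terms depend only on the increments of $B$ within $2\ell$ of $y$. Their sum is at most $C(1+[B^{y,\ell}])$ in absolute value, and its mean converges uniformly to $c\varphi$. Average over scales, and apply Lemmas \ref{l:ac} and \ref{l:scales}. We get
$$
0=\lambda\int_0^TE\,D\rho_s[\varphi]\,ds=-\lambda\int_0^TE[\rho(h_0)\,h_s(\varphi'')]\,ds .
$$
Divide by $T$ and let $T\to0$. Then $\lambda E[\rho\,B(\varphi'')]=0$ for all $\rho$ and $\varphi$, so $\lambda=0$.

Now \eqref{e:gen} says that $h_T=h_0$ a.s. The same then holds for $\hat h$, so its influence measure is $\delta_0$. This contradicts (b).
\end{proof}

\subsection*{The Cole--Hopf transform}

\begin{proposition}\label{p:ch}
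If \eqref{e:gen} holds with $\nu>0$, then $h$ started from $B$ is a KPZ equation.
\end{proposition}

\begin{proof}
First let $\beta=\lambda/\nu\ne0$. Fix a nonzero test function $\varphi\ge0$, and set
$$
Z=e^{\beta f},\quad X=\frac{\log Z(\varphi)}\beta,\quad
\pi=\frac{\varphi Z}{Z(\varphi)},\quad \Pi(y)=\frac{\int_{-\infty}^y\varphi'Z}{Z(\varphi)} .
$$
Let $\psi_x(y)=\eps^{-1}\psi((y-x)/\eps)$, where $\psi$ is a smooth probability density supported in $[-1,1]$. Let $f_\eps(x)=f(\psi_x)$. Write $X_\eps$ and $w$ for $X$ and $\pi$ computed from $f_\eps$, and set
$$
\pi_\eps=\int w(x)\psi_x\,dx,\qquad K_\eps=\int w(x)I\psi_x\,dx .
$$
Then $DX_\eps=\pi_\eps\,dy$ and $Dw(x)=\beta w(x)(\psi_x-\pi_\eps)\,dy$.

Apply \eqref{e:gen} to $\Phi=e^{\mathrm i\theta X_\eps}$. To do so, replace the integral in $X_\eps$ by Riemann sums, and pass to the limit with $\eps$ fixed. The two terms containing $\nu\,Dw$ cancel. With $U_\eps=\rho_s\Phi$, the integrand in \eqref{e:gen} is $\mathrm i\theta\,\Theta_\eps-\nu\theta^2E[U_\eps\int\pi_\eps^2]$, where
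\begin{multline}\label{e:Theta}
\Theta_\eps=E\,DU_\eps[\lambda K_\eps-\nu\pi_\eps]\\
+\lambda\beta\,E\Big[U_\eps\Big(\int w(x)\Big(\int\psi_xI\psi_x\Big)dx-\int\pi_\eps K_\eps\Big)\Big].
\end{multline}

We let $\eps\to0$. All limits below hold in $L^2$, since the oscillation of $B$ on a compact set has all exponential moments. Clearly $\pi_\eps\to\pi$ uniformly, $U_\eps\to U=\rho_se^{\mathrm i\theta X}$, and $DU_\eps\to DU$ in total variation.

Let $o_\eps$ be the modulus of continuity of $B$ at scale $\eps$ near the support of $\varphi$. For $x\le y-\eps$ we have $I\psi_x(y)=B_\eps'(x)$. The range $|x-y|<\eps$ contributes $O(o_\eps\sup w)$ to $K_\eps(y)$. Integrating by parts,
$$
K_\eps\to K=(\pi-\Pi)/\beta\qquad\text{uniformly.}
$$

Next, let $\bar\psi_x(z)=\int_z^\infty\psi_x$. Then $2\psi_x\bar\psi_x$ is another mollifier. With $\tilde B(x)=B(2\psi_x\bar\psi_x)$, we have $\int\psi_xI\psi_x=\tilde B'(x)/2$. Expand
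$$
e^{\beta B_\eps}\tilde B'=e^{\beta\tilde B}\big(\tilde B'+\beta(B_\eps-\tilde B)\tilde B'+O(e^{Co_\eps}o_\eps^3/\eps)\big).
$$
The process $(B_\eps-\tilde B)\tilde B'$ is stationary, with bounded moments and range of dependence $2\eps$. Its mean is
$$
\int(\bar\psi_x-\bar\psi_x^2)\,2\psi_x\bar\psi_x=2\big(\tfrac13-\tfrac14\big)=\tfrac16 .
$$
So $\int w\tilde B'\to K(\infty)+\beta/6$. Substituting in \eqref{e:Theta},
\begin{equation}\label{e:lim}
\Theta_\eps\to-\nu E\,DU[\Pi]+\nu\beta\,E\Big[U\Big(\frac{\beta^2}{12}-\frac{\Pi(\infty)}2-\int\pi^2+\int\pi\Pi\Big)\Big].
\end{equation}

Pin $B$ to zero at a point to the left of the support of $\varphi$. Apply \eqref{e:ibp} to $U/Z(\varphi)$ and the adapted process $g'=\varphi'Z$; all variables involved have all moments. By It\^o's formula, $\beta\int\varphi'Z\,dB=-Z(\varphi'')-\frac12\beta^2Z(\varphi')$. Hence
$$
E\,DU[\Pi]=E\Big[U\Big(\beta\int\pi\Pi-\frac{Z(\varphi'')}{\beta Z(\varphi)}-\frac\beta2\Pi(\infty)\Big)\Big].
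$$
The terms with $\Pi$ in \eqref{e:lim} cancel, and $\Theta_\eps\to E[U\mathfrak d]$, where
$$
\mathfrak d=\frac{\nu Z(\varphi'')}{\beta Z(\varphi)}+\frac{\nu\beta^3}{12}-\nu\beta\int\pi^2 .
$$

The functions $\rho$ determine conditional expectations given $h_0$. By stationarity and the Markov property, for every $\theta$ the process
$$
e^{\mathrm i\theta X(h_t)}-\int_0^te^{\mathrm i\theta X(h_s)}\Big(\mathrm i\theta\,\mathfrak d-\nu\theta^2\int\pi^2\Big)(h_s)\,ds
$$
is a martingale. Therefore $X(h_t)$ is a continuous semimartingale with drift rate $\mathfrak d$ and quadratic variation rate $2\nu\int\pi^2$, see Theorem II.2.42 of Jacod and Shiryaev (2003). Let $Z_t=\exp(\beta h_t-\nu\beta^4t/12)$. By It\^o's formula,
$$
Z_t(\varphi)-\nu\int_0^tZ_s(\varphi'')\,ds
$$
is a continuous local martingale with bracket $2\nu\beta^2\int_0^t\int\varphi^2Z_s^2\,dx\,ds$. By polarization, this extends to all test functions. Dividing this martingale measure by $\beta\sqrt{2\nu}\,Z$ gives a space-time white noise $\xi$, and
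$$
\partial_tZ=\nu\,\partial_x^2Z+\beta\sqrt{2\nu}\,Z\xi
$$
in the weak sense.

Let $\tau$ be the first time $|h_t(0)|$ reaches $M$. Brownian stationarity gives $E[Z_t(x)^2;t\le\tau]\le Ce^{C|x|}$. With this bound, the usual passage to the mild form and Gronwall's lemma apply, see Walsh (1986). They show that $Z$ is the It\^o solution up to time $\tau$. Now let $M\to\infty$.

If $\lambda=0$, apply \eqref{e:gen} directly to $\Phi(f)=e^{\mathrm i f(\varphi)}$. It shows that $h_t(\varphi)-\nu\int_0^th_s(\varphi'')\,ds$ is a continuous local martingale with bracket $2\nu t\int\varphi^2$. The same stopping argument identifies $h$ as the Edwards--Wilkinson solution.
\end{proof}

\subsection*{The proof of Theorem \ref{t:main}}

Two local growth processes that agree when started from $B$ have the same transition kernels. Indeed, modulo constants, every $f\in\cC$ is a $|\cdot|_p$-limit of functions $f_n$ from any set of full Wiener measure, with $[f_n]$ bounded. By \eqref{e:loc} and \eqref{e:couple}, the finite-dimensional laws of $h_t$, $t\le1$, are continuous along such sequences.

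So (c) implies (a) by Propositions \ref{p:gen} and \ref{p:ch}.

If $h$ satisfies (b), exchange the roles of $h$ and $\hat h$, and use Lemma \ref{l:pos} as well. We find that $\hat h$ is a KPZ equation. Hence so is $h$.

Finally, assume (d). Let $F_0$ be the mean increment of the limiting equation. By the moment bound in \eqref{e:noise}, $F_\ell(B)\to F_0(B)$ weakly in $L^2$. By Lemma \ref{l:mix}(iii) and dominated convergence, it converges in norm. The covariances in the definitions of $\mathsf v(F_\ell)$ and $\sigma_\ell$ have an integrable majorant. So these quantities converge to their Edwards--Wilkinson values, which are $0$ and $2\nu$. By \eqref{e:var}, (c) holds. \qed

\begin{proof}[Proof of Corollary \ref{c:rev}]
The semigroup is self-adjoint on square integrable functionals. For $\int\psi=0$, let $\mathfrak m$ be the spectral measure of $B(\psi)$. Then
$$
\Var J_t(\psi)=2\int(1-e^{-tu})\,d\mathfrak m,\qquad
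\Var E[J_t(\psi)|B]=\int(1-e^{-tu})^2\,d\mathfrak m .
$$
The first quantity is $O(t)$ by \eqref{e:var}, which holds in any frame. So $\int u\,d\mathfrak m<\infty$, and the second quantity is $o(t)$.

If $\int u\,d\mathfrak m>0$ for some $\psi$, then (c) holds and $h$ is a KPZ equation. Reversal changes the signs of $\lambda,a_0,a_1$, so they vanish. Otherwise $J_t$ is constant in $x$. Its covariance is integrable in $x$, so it is deterministic, and then zero by reversibility.
\end{proof}

\section{Two examples}\label{s:ex}

\subsection*{The KPZ equation}

We may take $\nu=1/2$ and $a_0=a_1=0$. The case $\lambda=0$ is a direct Gaussian computation. Otherwise $h=\beta_0^{-1}\log Z$, where $\partial_tZ=\frac12\partial_x^2Z+\beta_0Z\xi$. The rescaled process $h^\ell$ is of the same form, with $\beta=\sqrt\ell\,\beta_0$. We use two known facts.

First, the Green's function $Z(s,y;t,x)$ is positive and continuous. Its ratio to the heat kernel $p_{t-s}(x-y)$ has bounded moments of every positive and negative order, uniformly in $x,y$, $t-s\le1$ and bounded $\beta$. Solutions with $h_0\in\cC$ are continuous and stay in $\cC$. See Mueller and Nualart (2008) and Alberts, Janjigian, Rassoul-Agha and Sepp\"al\"ainen (2022). In particular, $h$ is a growth process.

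Second, $h$ started from $B$ is the limit of the height function of weakly asymmetric exclusion in equilibrium at density $1/2$, by Bertini and Giacomin (1997). So $B$ is stationary, and by shear invariance so is every $B+vx$. Run backward, the exclusion height function has the law of its negative, modulo a constant. So the reversal of $h$ is the KPZ equation with $-\beta_0$.

We check locality. The derivative of $h^\ell_1(0)$ in the initial condition $f$ is the probability measure proportional to $Z(0,y;1,0)e^{\beta f(y)}dy$. This gives (b). Let $M=1+|\beta|[f]$, and assume $f(0)=0$. The normalizing constant is at least $e^{-2M}\int_0^1Z(0,y;1,0)\,dy$. So the expected density at $y$ is at most $Cp_1(y)e^{M(3+|y|)}$. Splitting at $|y|=10M$, the expected integral of $(1+|y|)^p$ is at most $CM^p$. This gives \eqref{e:loc} for every $p>2$, with $q=p$.

For $f=0$, we have $\|Z_1(0)-1\|_2\le C|\beta|$. Together with $|\log Z|\le|Z-1|(1+1/Z)$, this bounds $F_\ell(0)$.

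The Malliavin derivative of $h^\ell_1(x)$ in the noise at $(s,y)$ is
$$
Z(s,y;1,x)Z_s(y)/Z_1(x).
$$
Started from $B$, by H\"older's inequality its $L^m$ norm is at most $Cp_{1-s}(x-y)e^{C|x-y|}$. The Clark--Ocone formula and Burkholder's inequality now give \eqref{e:noise}, with covariance at most $Ce^{-|x|}$.

Finally, expanding $Z$ to first order in $\beta\to0$ gives (d).

\subsection*{A linear equation with $p=2$}

Let $\xi,\xi'$ be independent space-time white noises, and consider
$$
\partial_th=\tfrac12\partial_x^2h+\tfrac12\big(h(x+1)+h(x-1)-2h(x)\big)+\xi+\one_{[0,1]}*\xi' .
$$
The deterministic part generates a L\'evy process $Y$, Brownian motion plus a rate one simple random walk. So $h$ is a growth process.

The Fourier mode $k$ has damping $k^2/2+1-\cos k$ and noise variance $1+2(1-\cos k)/k^2$. Its stationary variance is therefore $1/k^2$. Since linear functions are preserved, $h$ is Brownian. The damping is real, so $h$ is its own reversal.

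Here $F_\ell(f)=Ef(Y_{\ell^2}/\ell)-f(0)$ and $E(Y_{\ell^2}/\ell)^2=2$. So \eqref{e:loc} holds with $p=2$. Separate the event that $Y$ does not jump. This bounds the conditional covariance in \eqref{e:noise} by
$$
Ce^{-|x|}+C\ell e^{-\ell|x|}\le C/(1+|x|),
$$
so \eqref{e:noise} also holds with $p=2$.

Condition (b) holds because $Y_t$ has a density. For (c), the conditional mean of $J_t(\psi)$ is $O(t)$ in $L^2$, and its variance is of order $t$. The jumps and the second noise vanish under rescaling, which gives (d). But $h$ is not a KPZ equation. Thus Theorem \ref{t:main} and Corollary \ref{c:rev} both fail at $p=2$.

\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Adhikari, A. and Chatterjee, S. (2022). An invariance principle for the 1D KPZ equation. arXiv:2208.02492.

Alberts, T., Janjigian, C., Rassoul-Agha, F. and Sepp\"al\"ainen, T. (2022). The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

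Alvarez, L., Guichard, F., Lions, P.-L. and Morel, J.-M. (1993). Axioms and fundamental equations of image processing. {\it Arch. Rational Mech. Anal.} 123.

Bertini, L. and Giacomin, G. (1997). Stochastic Burgers and KPZ equations from particle systems. {\it Comm. Math. Phys.} 183.

Chatterjee, S. (2021). Local KPZ behavior under arbitrary scaling limits. arXiv:2110.01062.

Chatterjee, S. and Souganidis, P. E. (2021). Convergence of deterministic growth models. arXiv:2108.00538.

Funaki, T. and Quastel, J. (2015). KPZ equation, its renormalization and invariant measures. {\it Stoch. PDE: Anal. Comp.} 3.

Gon\c calves, P. and Jara, M. (2014). Nonlinear fluctuations of weakly asymmetric interacting particle systems. {\it Arch. Rational Mech. Anal.} 212.

Gubinelli, M. and Perkowski, N. (2018). Energy solutions of KPZ are unique. {\it J. Amer. Math. Soc.} 31.

Hairer, M. (2018). Renormalisation of parabolic stochastic PDEs. arXiv:1803.03044.

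Hairer, M. and Quastel, J. (2018). A class of growth models rescaling to KPZ. {\it Forum Math. Pi} 6.

Jacod, J. and Shiryaev, A. N. (2003). {\it Limit theorems for stochastic processes}, 2nd ed. Springer.

Kardar, M., Parisi, G. and Zhang, Y.-C. (1986). Dynamic scaling of growing interfaces. {\it Phys. Rev. Lett.} 56.

Matetski, K., Quastel, J. and Remenik, D. (2021). The KPZ fixed point. {\it Acta Math.} 227.

Mueller, C. and Nualart, D. (2008). Regularity of the density for the stochastic heat equation. {\it Electron. J. Probab.} 13.

Parekh, S. (2024). Moment-based approach for two erratic KPZ scaling limits. arXiv:2411.06571.

Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. {\it Lecture Notes in Math.} 1206.

Quastel, J. and Sarkar, S. (2023). Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. {\it J. Amer. Math. Soc.} 36.

Tsai, L.-C. (2024). Stochastic heat flow by moments. arXiv preprint.

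Varadhan, S. R. S. (1993). Nonlinear diffusion limit for a system with nearest neighbor interactions II. {\it Pitman Res. Notes Math.} 283.

Vir\'ag, B. (2020). The heat and the landscape I. arXiv preprint.

Walsh, J. B. (1986). An introduction to stochastic partial differential equations. {\it Lecture Notes in Math.} 1180.

\end{document}
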